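\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\varkappa}
\newcommand{\bn}{\mathbf n}
\newcommand{\bq}{\mathbf q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Modified scattering for large semi-relativistic waves]
{Large data modified scattering for the $3$-d semi-relativistic Hartree equation with repulsive Coulomb potential}
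\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $3$-d semi-relativistic Hartree equation
$$
i\partial_t u-\sqrt{1-\Delta}\,u=\big(|x|^{-1}*|u|^2\big)u .
$$
Modified scattering is known for small data \cite{pu}. We prove it for all sufficiently localized $H^1$ data, without smallness or symmetry. The phase correction is explicit and the convergence takes place in the energy space. Without any localization, modified scattering holds on a dense $G_\delta$ subset of the energy space. The equation has no pseudo-conformal law, and its dispersion degenerates at the light cone. We replace the missing law by an almost monotone functional built from the proper time, and we control the light cone by a transversal interaction Morawetz estimate.
\end{abstract}

\maketitle

\section{Introduction}

Hartree equations with nonlocal dispersion arise as mean field models of bosons moving at relativistic speeds \cite{es}. The Coulomb interaction is attractive for gravitating particles and repulsive for charged ones. This paper concerns the repulsive problem
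\begin{equation}\label{eq}
\begin{cases}
i\partial_tu-\La u=Vu,\quad V=|x|^{-1}*|u|^2\quad\text{in }\R^{1+3},\\
u(0)=u_0,
\end{cases}
\end{equation}
where $\La=\sqrt{1-\Delta}$. Any positive rest mass and coupling constant reduce to \eqref{eq} by scaling. We write
$$
v(\xi)=\frac{\xi}{\jb\xi},\qquad v=v(D),\qquad Z=v-\frac xt,
$$
so that $v(\xi)$ is the group velocity and $xe^{it\La}u=-te^{it\La}Zu$. The mass $\|u\|_2^2$ and the energy
$$
E=\|\La^{\frac12}u\|_2^2+P(t),\qquad P(t)=\frac12\int V|u|^2\,dx,
$$
are conserved, and all $H^{1/2}$ solutions are global \cite{le}. The Coulomb potential has long range, so the solutions are not asymptotically free \cite{co}. The question is whether a logarithmic phase is the only trace that the interaction leaves, however large the data are.

\begin{rk}
We recall what is known for the Coulomb interaction in three dimensions.

$(1)$ For small localized data and either sign of the interaction, modified scattering holds for the Schr\"odinger dispersion \cite{hn,kp,px}. Pusateri \cite{pu} proved it for $\sqrt{1-\Delta}$. Cho, Hwang and Yang \cite{chy}, whose paper was our starting point, adapted his method to $|\nabla|^\alpha$ with $\frac{17}{10}<\alpha<2$. These arguments are perturbative.

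$(2)$ For large data and the Schr\"odinger dispersion, Hirata \cite{hi} obtained weak convergence of a corrected profile. Recently Xie \cite{xie} proved modified scattering in $L^2$ in the repulsive case, for all $H^1$ data of finite variance. The a priori bounds in \cite{xie} come from the pseudo-conformal law, which is special to the Laplacian.

$(3)$ For large solutions of \eqref{eq}, bounds on the speed of propagation are available \cite{bfg}. We know of no earlier scattering result for general large data.
\end{rk}

Our main result is the following.

\begin{thm}[Modified scattering]\label{main}
Let $N=2000$. Suppose that $u_0\in H^1$ and $\jb x^Nu_0\in L^2$. Then the solution of \eqref{eq} satisfies
\begin{equation}\label{uniform}
\sup_{t\ge1}\Big(\|u(t)\|_{H^{\frac12+\frac1{200}}}+t^{-\frac12}\|xe^{it\La}u(t)\|_{H^{\frac12}}+tP(t)\Big)<\infty .
\end{equation}
Moreover, there is a unique $u_+\in H^{1/2}$ such that, with
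\begin{equation}\label{phase}
B(\xi)=\frac1{(2\pi)^3}\int\Big|\frac{\xi}{\jb\xi}-\frac{\sigma}{\jb\sigma}\Big|^{-1}|\widehat u_+(\sigma)|^2\,d\sigma ,
\end{equation}
we have
\begin{equation}\label{asympt}
\lim_{t\to\infty}\big\|u(t)-e^{-it\La-iB(D)\log t}u_+\big\|_{H^{\frac12}}=0 .
\end{equation}
In particular $\|u_+\|_2=\|u_0\|_2$ and $\|\La^{1/2}u_+\|_2^2=E$. The analogous statement holds as $t\to-\infty$.
\end{thm}

For data without decay we use the phase $\Phi(t,y)=\int_1^tV(t',t'y)\,dt'$.

\begin{thm}[Data in the energy space]\label{generic}
For every $u_0\in H^{1/2}$, the profile $e^{i\Phi(t,v)}e^{it\La}u(t)$ converges weakly in $H^{1/2}$ as $t\to\infty$. The convergence is strong for all $u_0$ in a dense $G_\delta$ subset of $H^{1/2}$.
\end{thm}

Let us describe the proof. For a classical particle with momentum $\xi$ at a point $|x|<t$, the quantity
$$
t\jb\xi-x\cdot\xi-\sqrt{t^2-|x|^2}
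$$
is nonnegative and vanishes exactly when $v(\xi)=x/t$. Sum it over the particles and add $tP$. The Coulomb forces then drop out of the time derivative. The remaining terms are nonpositive, because straight lines maximize the proper time. In Section 3 we prove a version of this fact for \eqref{eq}. Since $\La$ is nonlocal, the solution leaks out of every fixed cone, and we have to move the vertex of the cone by $t^\ep$. This gives the expected decay with a loss of $t^\ep$.

The loss matters, because the scattering argument needs the endpoint bounds. It is governed by the energy that stays near the light cone. For example, a lump of unit size with mass $t^{-1/2}$ and frequency $t^{1/2}$ carries energy of order one and is compatible with all the bounds of Section 3. In Section 4 we exclude such behavior by an interaction estimate. It pairs the momentum density with the energy density, and it acts only in directions transversal to the motion. For this choice the kinetic and Coulomb terms both have the good sign, and the exchange of energy through the potential is negligible.

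Several ideas are borrowed. Interaction Morawetz estimates go back to \cite{ckstt}. Weights that depend on only some of the directions appear in \cite{pv}, the sign of the Hartree term is used in \cite{gv}, and the subtraction of a local mean velocity is used in \cite{dm}. Time integrability of $\|Zu\|_2^2$ is a nonlinear analogue of the propagation estimates of linear scattering theory \cite{dg}. Section 5 works in physical space as in \cite{px,xie}, and its test function of truncated amplitude is close to the one in \cite{xie}.

\begin{rk}
The numbers $N$ and $\frac1{200}$ have not been optimized. Theorem \ref{main} is false for the attractive sign, because of solitary waves \cite{fjl}. In contrast with the small data theory, we obtain neither pointwise decay nor a rate in \eqref{asympt}. We do not know whether the convergence in Theorem \ref{generic} is strong for all data. The positive rest mass is used in an essential way, so the dispersions $|\nabla|^\alpha$ are not covered.
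\end{rk}

Section 2 collects localization bounds and conservation laws. Section 3 proves time decay with a small loss, and Section 4 removes the loss and proves \eqref{uniform}. The proofs of both theorems are completed in Section 5. The appendix contains the linear lemmas.

{\it Notation}.

\noindent$\bullet$ $D=-i\nabla$, $\jb x=(1+|x|^2)^{1/2}$, $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, $\|f\|_p=\|f\|_{L^p}$, $\|f\|_{H^k}=\|\La^kf\|_2$ and $(f,h)=\int f\bar h\,dx$. Repeated indices are summed, and $A:A'=A_{jk}A'_{jk}$ for matrices.

\noindent$\bullet$ $y=x/t$, $\rho=|u|^2$, $g=\La^{1/2}u$ and $\bn=(v,\La^{-1})$. The symbol of $\bn$ is a unit vector in $\R^4$. The open unit ball of $\R^3$ is $\B$.

\noindent$\bullet$ For operators, $A\circ A'=\frac12(AA'+A'A)$ and $\E[A]=(Au(t),u(t))$.

\noindent$\bullet$ Double integrals are taken in $dx\,dx'$. In them, $z=x-x'$ and a prime means evaluation at $x'$.

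\noindent$\bullet$ A \emph{weight} is a positive function with $m(x)\le C\jb{x-x'}^Cm(x')$.

\noindent$\bullet$ Implicit constants may depend on $u_0$, on fixed cutoffs and on the order of differentiation, but never on time. We assume $u_0\ne0$.

\section{Global solutions}

We use the following result of Lenzmann \cite{le}.

\begin{thm}\label{gwp}
Let $k\ge\frac12$ and $u_0\in H^k$. Then \eqref{eq} has a unique solution $u\in C(\R;H^k)\cap C^1(\R;H^{k-1})$. It conserves mass and energy, and it depends continuously on $u_0$ on bounded time intervals. Moreover $\|V\|_\infty\lesssim\|u\|_{H^{1/2}}^2$ and $\|Vu\|_{H^{1/2}}\lesssim\|u\|_{H^{1/2}}^3$.
\end{thm}

Until the end of Section 4, $u_0$ is as in Theorem \ref{main}. We set
$$
\ep=\frac2N=10^{-3},\qquad R=R(t)=t^\ep .
$$

\begin{lm}\label{local}
For $t\ge1$ we have
\begin{gather}
\|u\|_{H^1}+\|u\|_4^2\lesssim t,\label{h1}\\
\|\jb y^2u\|_{L^2(|x|\ge t+2R)}+\|\bn u\|_{L^2(|x|\ge t+3R)}\lesssim t^{-2}.\label{ext}
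\end{gather}
In particular $xu(t)\in H^{1/2}$, by interpolation.
\end{lm}

\begin{proof}
The estimate $\|e^{-it\La}f\|_{L^4(\R^{1+3})}\lesssim\|f\|_{H^{1/2}}$ of \cite{str} and Duhamel's formula give $\int_t^{t+1}\|u\|_4^4\,dt'\lesssim1$. The propagator $U(t)$ of $\La+V(t)$ is unitary. Hence the growth rate of $\|\nabla u\|_2$ is at most $\|u\nabla V\|_2\le\|\nabla V\|_6\|u\|_3\lesssim\|u\|_4^2$. Together with $\|u\|_4^2\le\|u\|_3\|u\|_6$ this proves \eqref{h1}.

For \eqref{ext} we use exponential weights (compare the maximal velocity bounds of \cite{bfg}). Let $|\theta|=1$. Conjugation by $e^{\theta\cdot x/2}$ leaves $V$ unchanged and turns $\La$ into the multiplier with symbol $(1+(\xi+i\theta/2)^2)^{1/2}=a+ib$. From $ab=\theta\cdot\xi/2$ and $a^2-b^2=|\xi|^2+\frac34$ we get $|b|\le\frac12$. Thus, if $f$ is supported in $|x|\le r$,
$$
\int e^{\theta\cdot x}|U(t)f|^2dx\le e^{t+r}\|f\|_2^2 .
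$$
The average of $e^{\theta\cdot x}$ over $\theta$ is comparable to $e^{|x|}/\jb x$. Splitting $u_0$ at $|x|=r$, we find for $r\ge R$ that
$$
\|u(t)\|_{L^2(|x|\ge t+2r)}\lesssim r^{-N}+(t+r)^{\frac12}e^{-r/2}\lesssim r^{-N}.
$$
Summation over dyadic $r$ bounds the first term of \eqref{ext} by $CR^{-N}=Ct^{-2}$. The bound for the second term follows, since the kernel of $\bn$ decays exponentially away from the origin.
\end{proof}

We next record the local conservation laws. To a real symmetric kernel $\kappa(\xi,\eta)$ we associate the real density
$$
d_\kappa(x)=(2\pi)^{-6}\int_{\R^6}e^{ix\cdot(\eta-\xi)}\kappa(\xi,\eta)\overline{\widehat u(\xi)}\,\widehat u(\eta)\,d\xi d\eta .
$$
Let $\mathbf j$, $e$, $p$ and $\Theta$ be the densities with the kernels
$$
\frac{\xi+\eta}{\jb\xi+\jb\eta},\qquad\frac{\jb\xi+\jb\eta}2,\qquad\frac{\xi+\eta}2,\qquad\frac{(\xi+\eta)\otimes(\xi+\eta)}{2(\jb\xi+\jb\eta)} .
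$$
Thus $e=\re\bar u\La u$ and $p=\re\bar uDu$. Since $\jb\xi^2-\jb\eta^2=(\xi-\eta)\cdot(\xi+\eta)$, we have in the sense of distributions
\begin{equation}\label{laws}
\partial_t\rho+\nabla\cdot\mathbf j=0,\qquad\partial_te+\nabla\cdot p=\mathcal S,\qquad\partial_tp+\nabla\cdot\Theta=-\rho\nabla V,
\end{equation}
where $\int\psi\mathcal S\,dx=\E\big[i[V,\psi\circ\La]\big]$. These densities have no pointwise positivity, so we compare them with
$$
\tilde e=|g|^2,\qquad\tilde p=\re\bar g\,vg,\qquad\widetilde\Theta_{jk}=\re\overline{v_jg}\,v_kg .
$$
Let $m$ be a weight, and suppose that $|\partial^\nu\phi|\lesssim m$ for all $|\nu|\ge2$. Then
\begin{align}
\Big|\int\phi\,(\rho-|\bn u|^2)\Big|+\Big|\int\phi\,(\mathbf j-\re\bar u\,vu)\Big|&\lesssim\int m|\La^{-1}u|^2,\label{comp0}\\
\Big|\int\phi\,(e-\tilde e)\Big|+\Big|\int\phi\,(p-\tilde p)\Big|+\Big|\int\phi\,(\Theta-\widetilde\Theta)\Big|&\lesssim\int m|\La^{-1}g|^2 .\label{comp1}
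\end{align}
Indeed, each difference has a symmetric kernel that vanishes on the diagonal. Its order is $0$ in \eqref{comp0} and $1$ in \eqref{comp1}, and Lemma \ref{kernel} applies.

Finally, test the last law in \eqref{laws} with $x$ times a cutoff at radius $r$, use \eqref{comp1}, and let $r\to\infty$. Since $-\int\rho\,x\cdot\nabla V=P$, we obtain
\begin{equation}\label{virial}
\frac d{dt}\int x\cdot p\,dx=\E[\La-\La^{-1}]+P=E-\E[\La^{-1}].
\end{equation}

\section{Time decay}

Fix a smooth nondecreasing function $h$ with $h(r)=1$ for $r\le0$ and $h(r)=r$ for $r\ge2$. We define
$$
s=t+5R,\quad d=R\,h\Big(\frac{s-|x|}R\Big),\quad\tau=\sqrt{d(2s-d)},\quad\Gamma=\frac s\tau,\quad\bq=\frac{(x,\tau)}s .
$$
On $\Omega=\{|x|\le t+3R\}$ we have $\tau=\sqrt{s^2-|x|^2}$ and $|\bq|=1$. On the whole space,
\begin{equation}\label{tau}
R\le d\le s,\quad sd\le\tau^2\le2sd,\quad\Gamma\ge1,\quad|\partial_x^\nu\tau|\lesssim\tau d^{-|\nu|},\quad|\partial_t\tau|\lesssim\Gamma .
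\end{equation}
Since $d$ is Lipschitz, the powers of $\tau$ are weights, uniformly in $t$. From \eqref{tau} and $|\nabla\tau^2|\lesssim s$ we also get
\begin{equation}\label{holder}
|\nabla\bq|\lesssim t^{-\frac12},\qquad|\Gamma^{-1}(x)-\Gamma^{-1}(x')|^2\lesssim\frac{|x-x'|}t .
\end{equation}
The functional and its dissipation are
$$
\mathcal L(t)=sE-\int x\cdot p\,dx-\int\tau\rho\,dx,\qquad K(t)=\int\Gamma\,|(\bn-\bq)u|^2dx .
$$

\begin{prop}\label{mono}
For all sufficiently large $t$,
\begin{align}
\mathcal L&=\frac s2\|(\bn-\bq)u\|_{H^{\frac12}}^2+sP+O(1),\label{coer}\\
\frac{d\mathcal L}{dt}&\le-\frac14K+5\dot R\Big(E-\int\Gamma\rho\,dx\Big)+Ct^{-1-\ep}.\label{diss}
\end{align}
\end{prop}

\begin{proof}
Since $\bn\La=(D,1)$ and $n_kn_k=1$, we have the identity
$$
\frac s2(n_k-q_k)\La(n_k-q_k)=s\La-x_j\circ D_j-\tau+\frac s2(|\bq|^2-1)\circ\La-\frac s4[q_k,[q_k,\La]] .
$$
The last term is uniformly bounded on $L^2$, by \eqref{holder} and \eqref{lip}. The function $|\bq|^2-1$ vanishes on $\Omega$ and is $O(\jb y^2)$. By Lemma \ref{local} the expectation of the corresponding term is $O(s\cdot t^{-2}\cdot t)$. This proves \eqref{coer}.

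For \eqref{diss} we set
$$
m=s^3\tau^{-5},\qquad\mathcal W=\int m|\La^{-1}u|^2dx .
$$
By \eqref{tau}, the derivatives of $\Gamma$ and $\nabla\tau$ of order at least two are $O(m)$. On $\Omega$ we have $\partial_t\tau=(1+5\dot R)\Gamma$ and $(-\nabla\tau,1)=\Gamma\bq$. Hence \eqref{laws}, \eqref{comp0} and \eqref{ext} give
\begin{align*}
&\frac d{dt}\int\tau\rho-5\dot R\int\Gamma\rho-\E[\La^{-1}]\\
&\quad=\int\Big(\frac\Gamma2\big(|u|^2+|\bn u|^2\big)+\re\bar u\,(\nabla\tau\cdot v-\La^{-1})u\Big)dx+O(\mathcal W+t^{-3})\\
&\quad=\frac12K+O(\mathcal W+t^{-3}).
\end{align*}
In view of \eqref{virial}, it remains to show that
\begin{equation}\label{W}
\mathcal W\le4R^{-2}K+C(sR)^{-1}.
\end{equation}

Put $\psi=m\Gamma^{-2}=s\tau^{-3}$ and $J=\int\psi\rho$. The fourth component of $\bn-\bq$ is $\La^{-1}-\Gamma^{-1}$, and $m\le R^{-2}\Gamma$. Therefore $\mathcal W\le2R^{-2}K+2J$. On the other hand $J\le\|\psi u\|_{H^{-1/2}}\|u\|_{H^{1/2}}$, and $m^{-1/2}\psi^2=\tau^{-2}\psi^{1/2}$. By the energy bound and \eqref{calc},
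$$
J^2\lesssim(\La^{-1}\psi u,\psi u)\le\|m^{\frac12}\psi^{-1}\La^{-1}\psi u\|_2\,\|m^{-\frac12}\psi^2u\|_2\lesssim(sR)^{-1}\mathcal W^{\frac12}J^{\frac12}.
$$
Thus $J\lesssim\mathcal W^{1/3}(sR)^{-2/3}$. Young's inequality gives $2J\le\frac12\mathcal W+C(sR)^{-1}$, and \eqref{W} follows.
\end{proof}

\begin{cor}\label{rough}
For all sufficiently large $t$,
$$
\|(\bn-\bq)u\|_{H^{\frac12}}^2+\|(\bn-\bq)g\|_2^2+\|Zg\|_2^2+P\lesssim t^{\ep-1}.
$$
\end{cor}

\begin{proof}
Dropping the negative terms in \eqref{diss} gives $\mathcal L\lesssim t^\ep$. By \eqref{coer} this bounds the first and last terms. For the other two we use $\|[\La^{1/2},\bq]\|_{L^2\to L^2}\lesssim t^{-1/2}$ and
\begin{equation}\label{shift}
Z=\frac st\Big(v-\frac xs\Big)-\frac{5R}tv .\qedhere
\end{equation}
\end{proof}

\section{Weighted energy estimate}

In this section we prove \eqref{uniform}. The transfer of energy between frequencies will be controlled by
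$$
\cI(t)=\iint\frac{\rho\rho'}{|x-x'|^2},
$$
which is finite by Hardy's inequality. This quantity also plays a central role in the small data argument of \cite{px}.

\begin{prop}[Interaction estimate]\label{mor}
For all sufficiently large $T$,
$$
\int_T^{2T}\cI(t)\,dt\lesssim T^{-\frac1{11}} .
$$
\end{prop}

\begin{prop}[Weighted energy estimate]\label{sharp}
The bound \eqref{uniform} holds, and
\begin{equation}\label{prop-est}
\int_1^\infty\|Zu\|_2^2\,dt<\infty .
\end{equation}
\end{prop}

In Subsections 4.1--4.3, $T$ is large, $T\le t\le2T$, and
$$
\ka=T^{\ep-1},\qquad\ell=T^{\frac15},\qquad L=\ell^{\frac32}=T^{\frac3{10}} .
$$

\subsection{Two preliminary bounds}

\begin{lm}\label{exchange}
Let $0\le\delta\le\frac15$ and let $\psi$ be real, bounded and Lipschitz. Then
$$
\big|\E\big[i[V,\psi\circ\La^{1+\delta}]\big]\big|\lesssim\|\psi\|_\infty\big(T^{5\delta}\,\cI\log T+T^{-2}\big).
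$$
\end{lm}

\begin{proof}
Away from the origin the kernel $k$ of $\La^{1+\delta}$ is real and even, and $|k(z)|\lesssim|z|^{-4-\delta}e^{-|z|/2}$. The expectation equals
$$
-\iint\frac{\psi+\psi'}2\,(V-V')\,k(z)\im(\bar uu').
$$
Let $G=|x|^{-2}*\rho$, so that $\int G\rho=\cI$. By the Cauchy--Schwarz inequality,
$$
|V-V'|\le|z|\int\frac{\rho(x'')\,dx''}{|x-x''||x'-x''|}\le|z|\sqrt{GG'} .
$$
Hence the region $|z|\ge T^{-5}$ contributes at most $\|\psi\|_\infty\,\cI\int_{|z|\ge T^{-5}}|z||k|\,dz$. In the remaining region we use $|\im(\bar uu')|\le|u||u-u'|$. By \eqref{h1} its contribution is bounded by $\|\psi\|_\infty$ times
$$
\|\nabla V\|_6\|u\|_3\|\nabla u\|_2\int_{|z|\le T^{-5}}|z|^2|k|\,dz\lesssim T^{2-5(1-\delta)} .\qedhere
$$
\end{proof}

For $r\ge1$ and $x_0\in\R^3$ we put
\begin{equation}\label{cell}
\chi=\Big\langle\frac{x-x_0}r\Big\rangle^{-4},\quad d\pi=\frac{dx_0}{r^3},\quad\mathsf e=\|\chi g\|_2^2,\quad\mathsf n=\|\chi\La^{-1}g\|_2^2 .
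\end{equation}
By \eqref{calc} we have $\mathsf n\lesssim\mathsf e\lesssim1$. Also $\chi^2\chi'^2\lesssim\jb{z/r}^{-8}\sim\int\chi^2\chi'^2d\pi$. Since $\jb{z/r}^{-8}\le r/|z|$, Corollary \ref{rough} gives
\begin{equation}\label{locmass}
\sup_{x_0}\|\chi u\|_2^4+\int\|\chi u\|_2^4\,d\pi\lesssim r\ka .
\end{equation}

\begin{lm}\label{N}
For $r\ge1$ we have
$$
\mathcal N_r:=\iint\jb{z/r}^{-8}|\La^{-1}g|^2|g'|^2\sim\int\mathsf{e\,n}\,d\pi\lesssim r\ka .
$$
\end{lm}

\begin{proof}
Let $\mathsf m=\re(\chi\La^{-1}g,\chi g)=\re(\La^{1/2}\chi^2\La^{-1/2}u,u)$. By \eqref{calc}, $|\mathsf m|\lesssim\|\chi u\|_2^2$. Moreover,
$$
\mathsf{e\,n}=\mathsf m^2+\mathsf e\min_{c\in\R}\|\chi(\La^{-1}-c)g\|_2^2 .
$$
Take $c=\Gamma^{-1}(x_0)$ and integrate in $x_0$. By \eqref{locmass}, \eqref{holder} and Corollary \ref{rough}, the result is $O(r\ka+\ka+r/t)$.
\end{proof}

\subsection{The transversal interaction functional}

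Fix a radial $\zeta\in C_0^\infty(\{|y|<3\})$ with $0\le\zeta\le1$ and $\zeta=1$ for $|y|\le2$. For $y,z\in\R^3$ let
$$
a(y,z)=\sqrt{\ell^2+|y\times z|^2},\qquad\beta(y,z)=\zeta(y)\zeta(z/L)\nabla_za(y,z).
$$
With $\Pi(y)=|y|^2I-y\otimes y$ we have $a^2=\ell^2+z\cdot\Pi z$. By the Cauchy--Schwarz inequality for the form $\Pi$,
\begin{equation}\label{hess}
\nabla_za=\frac{\Pi z}a,\qquad\nabla_z^2a=\frac\Pi a-\frac{\Pi z\otimes\Pi z}{a^3}\ge\frac{\ell^2}{a^3}\,\Pi .
\end{equation}
The field $\beta$ is bounded, odd in $z$ and orthogonal to $y$. Each derivative in $z$ costs a factor $\ell^{-1}$, and each derivative in $y$ costs a factor $L/\ell$. We define
$$
\bar y=\frac{x+x'}{2t},\qquad b(t,x,x')=\beta(\bar y,z),\qquad\mathcal M(t)=\iint(b\cdot p)\,e' .
$$
Then $b$ has compact support, contained in $\{|z|\le3L\}$, and $|\partial_{t,x,x'}^\nu b|\lesssim\ell^{-|\nu|}$.

The good term in the derivative of $\mathcal M$ involves the matrix
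$$
\cG(x,x')=\widetilde\Theta\,\tilde e'+\tilde e\,\widetilde\Theta'-\tilde p\otimes\tilde p'-\tilde p'\otimes\tilde p .
$$
It is nonnegative, since $(\theta\cdot\tilde p)^2\le\tilde e\;\theta\cdot\widetilde\Theta\theta$ for all $\theta\in\R^3$. Expanding the products shows that $\cG$ does not change when $v$ is replaced by $v-c$ with $c\in\R^3$. The choice $c=y$ gives
$$
|\cG|\lesssim|Zg|^2|g'|^2+|g|^2|(Zg)'|^2+t^{-2}|z|^2|g|^2|g'|^2 .
$$
Therefore, by Corollary \ref{rough},
\begin{equation}\label{G}
\iint\jb{z/L}^{-2}|\cG|\lesssim\ka .
\end{equation}
We set
$$
\mathcal D(t)=\iint\zeta(\bar y)\zeta(z/L)\,\nabla_z^2a(\bar y,z):\cG\ \ge0 .
$$

\begin{lm}\label{deriv}
We have $|\mathcal M|\lesssim\ka^{1/2}$ and
$$
\frac{d\mathcal M}{dt}\ge\frac12\mathcal D-C\big(L^{-1}\ka+\ka^{\frac12}\,\cI\log T\big).
$$
\end{lm}

\begin{proof}
Put $\Xi(x)=\int b\,e'\,dx'$ and $\psi(x')=\int b\cdot p\,dx$. By \eqref{laws}, $\frac{d}{dt}\mathcal M=\mathcal M_1+\mathcal M_2+\mathcal M_3$, where
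\begin{gather*}
\mathcal M_1=\iint\big(\partial_tb_j\,p_je'+\partial_{x_k}b_j\,\Theta_{jk}e'+\partial_{x_k'}b_j\,p_jp_k'\big),\\
\mathcal M_2=-\int\rho\,\nabla V\cdot\Xi,\qquad\mathcal M_3=\int\psi\,\mathcal S .
\end{gather*}

{\it Estimate of $\mathcal M_1$}. Each term has the form $\iint\phi\,d_1d_2'$, where $d_1,d_2$ are components of $e,p,\Theta$. The derivatives of $\phi$ of order at least two are $O(\ell^{-3}\jb{z/L}^{-8})$. First replace $d_1$ by $\tilde d_1$, for fixed $x'$. By \eqref{comp1}, the error is a function of $x'$ which is bounded, with all its derivatives, by the weight
$$
m_1=\ell^{-3}\jb{\cdot/L}^{-8}*|\La^{-1}g|^2 .
$$
By \eqref{comp1} and \eqref{calc}, its integral against $d_2$ is $O(\int m_1|g|^2)$. Next replace $d_2$ by $\tilde d_2$, for fixed $x$. This costs $\int m_1|\tilde d_1|\lesssim\int m_1|g|^2$. By Lemma \ref{N} both errors are $O(\ell^{-3}\mathcal N_L)=O(L^{-1}\ka)$.

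After these replacements, the chain rule turns the integrand into
$$
\partial_{z_k}\beta_j\big(\widetilde\Theta_{jk}\tilde e'-\tilde p_j\tilde p_k'\big)+\frac1{2t}\partial_{y_k}\beta_j\Big((\widetilde\Theta_{jk}-y_k\tilde p_j)\tilde e'+\tilde p_j(\tilde p_k-y_k\tilde e)'\Big).
$$
Since $\nabla_z\beta$ is invariant under $x\leftrightarrow x'$, the first term integrates to $\frac12\iint\nabla_z\beta:\cG$. This equals $\frac12\mathcal D+O(L^{-1}\ka)$ by \eqref{G}, the error coming from the derivative of $\zeta(z/L)$. In the second term,
$$
\widetilde\Theta_{jk}-y_k\tilde p_j=\re\overline{v_jg}\,Z_kg,\qquad\tilde p_k-y_k\tilde e=\re\bar g\,Z_kg .
$$
Its integral is therefore $O(T^{-1}L\ell^{-1}\ka^{1/2})=O(L^{-1}\ka)$.

{\it Estimate of $\mathcal M_2$}. For a unit vector $\theta$, \eqref{hess} gives $\theta_j\theta_k\partial_{x_k}b_j\ge-CL^{-1}$. Since $\tilde e\ge0$, \eqref{comp1} with the constant weight $\ell^{-3}$ yields $\theta_j\theta_k\partial_k\Xi_j\ge-CL^{-1}$. Hence
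$$
\mathcal M_2=\frac12\iint\frac{z\cdot(\Xi-\Xi')}{|z|^3}\rho\rho'\ge-CL^{-1}P\ge-CL^{-1}\ka .
$$

{\it Estimate of $\mathcal M_3$ and $\mathcal M$}. Here we use the transversality. Since $b\cdot\bar y=0$, we have $b\cdot y=b\cdot z/(2t)$. Also $p-ye=\re\bar u\,Z\La u$. Thus
$$
\psi(x')=\int\frac{b\cdot z}{2t}\,e\,dx+\re(Z_j\La u,b_ju).
$$
Multiplication by a bounded Lipschitz function is bounded on $H^{1/2}$, and
$$
\|Z\La u\|_{H^{-\frac12}}\lesssim\|Zg\|_2+t^{-1}\lesssim\ka^{\frac12}.
$$
It follows that $\|\psi\|_{W^{1,\infty}}\lesssim L/T+\ka^{1/2}\lesssim\ka^{1/2}$. This bounds $\mathcal M=\int\psi e$, and Lemma \ref{exchange} with $\delta=0$ bounds $\mathcal M_3$.
\end{proof}

\subsection{Proof of Proposition \ref{mor}}

The following uncertainty inequality shows that $\mathcal D$ controls $\cI$.

\begin{lm}\label{uncert}
We have $\cI\lesssim\big(\ell\,\mathcal D+\ell^{-1/2}\ka\big)\log T$.
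\end{lm}

\begin{proof}
We use \eqref{cell} with $r=\ell$ and put $f=\chi u$. The region $|z|\ge\ell$ contributes at most $2P/\ell$ to $\cI$. The region $|z|\le T^{-5}$ contributes $O(T^{-5}\|u\|_4^4)=O(T^{-3})$. Hence
\begin{equation}\label{split}
\cI\lesssim\int\cI_0[f]\,d\pi+\frac\ka\ell,\qquad\cI_0[f]:=\iint_{T^{-5}\le|z|\le\ell}\frac{|f|^2|f'|^2}{|z|^2} .
\end{equation}
The integral of the kernel of $\cI_0$ over any plane is $O(\log T)$. Let $|\theta|=1$. Young's inequality and the embedding $\dot H^{1/2}(\R^2)\subset L^4(\R^2)$, applied on the planes orthogonal to $\theta$, give
\begin{equation}\label{plane}
\cI_0[f]\lesssim\Big(\int|\theta\times(\xi-\xi_0)|\,|\widehat f|^2d\xi\Big)^2\log T .
\end{equation}
Here $\xi_0\in\R^3$ is arbitrary, because $\cI_0[f]$ depends only on $|f|$. Moreover, for a multiplier $q$ of order zero, Lemma \ref{kernel} gives
\begin{equation}\label{comm}
\|q(D)\La^{\frac12}f-\chi q(D)g\|_2\lesssim\ell^{-1}\mathsf n^{\frac12}\lesssim\ell^{-1}\mathsf e^{\frac12}.
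\end{equation}
From \eqref{plane} with $\xi_0=0$, the Cauchy--Schwarz inequality and \eqref{comm}, we get
\begin{equation}\label{plane2}
\cI_0[f]\lesssim\mathsf e\,\big(\|\chi\,(\theta\times v)g\|_2^2+\ell^{-2}\mathsf n\big)\log T\lesssim\mathsf e^2\log T .
\end{equation}

Now let
$$
y_0=\frac{x_0}t,\quad c=\frac1{\mathsf e}\int\chi^2\tilde p,\quad\mathsf b=\|\chi(v-y_0)g\|_2^2,\quad\mathsf v=\mathsf e\,\|\chi\,y_0\times(v-c)g\|_2^2 .
$$
Corollary \ref{rough} gives $\sup_{x_0}\mathsf b+\int\mathsf b\,d\pi\lesssim\ka+\ell^2T^{-2}\lesssim\ka$. By the choice of $c$,
\begin{equation}\label{var}
\mathsf b=\|\chi(v-c)g\|_2^2+\mathsf e|c-y_0|^2,\qquad\mathsf v=\frac12\iint\chi^2\chi'^2\,\Pi(y_0):\cG .
\end{equation}
We claim that
\begin{equation}\label{claim}
\cI_0[f]\lesssim\big(\mathbf 1_{|y_0|\le2}\,\mathsf v+(\ell\ka)^{\frac12}\mathsf b+\ell^{-2}\mathsf{e\,n}\big)\log T .
\end{equation}

({\it Case:} $|y_0|\le\frac12$) Choose $\xi_0$ with $v(\xi_0)=y_0$. Then
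$$
|\xi-\xi_0|\lesssim\jb\xi|v(\xi)-y_0|,\qquad\jb\xi\lesssim1+\jb\xi|v(\xi)-y_0|^2 .
$$
The first inequality, \eqref{plane} and \eqref{comm} give $\cI_0[f]\lesssim\mathsf e(\mathsf b+\ell^{-2}\mathsf n)\log T$. The second gives $\mathsf e\lesssim\|f\|_2^2+\mathsf b+\ell^{-2}\mathsf e$. Thus $\mathsf e\lesssim(\ell\ka)^{1/2}$ by \eqref{locmass}, and \eqref{claim} follows.

({\it Case:} $|y_0|>\frac12$, $|c-y_0|\ge\frac14$) By \eqref{var}, $\mathsf e\le16\,\mathsf b$. So $\mathsf e^2\lesssim\ka\,\mathsf b$, and \eqref{plane2} suffices.

({\it Case:} $|y_0|>\frac12$, $|c-y_0|<\frac14$) By \eqref{comm}, $|c|\le1+C\ell^{-1}$. Hence $|y_0|\le2$ and $|c|\ge\frac14$. Take $\theta=c/|c|$ in \eqref{plane2} and write
$$
c\times v=y_0\times(v-c)+(c-y_0)\times(v-c).
$$
By \eqref{var} we get $\mathsf e\|\chi(\theta\times v)g\|_2^2\lesssim\mathsf v+\mathsf b^2$. This proves \eqref{claim}.

We integrate \eqref{claim} in $x_0$. By Lemma \ref{N}, the last two terms in the bracket give $O(\ell^{1/2}\ka^{3/2}+\ell^{-1}\ka)=O(\ell^{-1/2}\ka)$. For the first term, note that $\zeta\Pi$ is Lipschitz and that $|y_0-\bar y|\le\ell t^{-1}(\chi\chi')^{-1/4}$. Since $\cG\ge0$, \eqref{var} yields
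$$
\int_{|y_0|\le2}\mathsf v\,d\pi\lesssim\iint\jb{z/\ell}^{-7}\Big(\zeta(\bar y)\Pi(\bar y)+\frac\ell tI\Big):\cG .
$$
By \eqref{hess}, the part containing $\zeta\Pi$ is $O(\ell\mathcal D)$ on the region $|z|\le L$. Everything else is bounded by $C\ell L^{-1}\iint\jb{z/L}^{-2}|\cG|\lesssim\ell^{-1/2}\ka$. In view of \eqref{split}, the lemma is proved.
\end{proof}

We integrate Lemma \ref{deriv} over $[T,2T]$ and insert the result in Lemma \ref{uncert}. This gives
$$
\int_T^{2T}\cI\,dt\lesssim\big(\ell\ka^{\frac12}+\ell^{-\frac12}T\ka\big)\log T+\ell\ka^{\frac12}(\log T)^2\int_T^{2T}\cI\,dt .
$$
Here $\ell\ka^{1/2}=T^{-3/10+\ep/2}$ and $\ell^{-1/2}T\ka=T^{-1/10+\ep}$. For large $T$ the last term is absorbed, and Proposition \ref{mor} follows. \qed

\subsection{Proof of Proposition \ref{sharp}}

Let $\delta=\frac1{100}$. By Lemma \ref{exchange} with $\psi=1$ and Proposition \ref{mor}, the variation of $\E[\La^{1+\delta}]$ over $[T,2T]$ is $O(T^{\frac1{20}-\frac1{11}}\log T)$. Summing over dyadic $T$, we obtain
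\begin{equation}\label{higher}
\sup_{t\ge1}\|u(t)\|_{H^{(1+\delta)/2}}<\infty .
\end{equation}

We can now estimate the cost of moving the cone in \eqref{diss}. Let
$$
\eta=t^{-\frac17},\qquad\La_\eta=(\La^{-1}+\eta)^{-1},\qquad\Gamma_\eta=(\Gamma^{-1}+\eta)^{-1}\le\Gamma .
$$
Since $\La-\La_\eta\le\eta^\delta\La^{1+\delta}$, \eqref{higher} gives $\E[\La-\La_\eta]\lesssim t^{-1/700}$. Next,
$$
\La_\eta-\Gamma_\eta=\La_\eta\Gamma_\eta(\Gamma^{-1}-\La^{-1})-\La_\eta[\La^{-1},\Gamma_\eta].
$$
By Corollary \ref{rough}, \eqref{holder} and \eqref{lip}, the expectation of this operator is $O(\eta^{-3}t^{(\ep-1)/2})=O(t^{-1/15})$. Therefore
$$
E-\int\Gamma\rho\le P+\E[\La-\La_\eta]+\E[\La_\eta-\Gamma_\eta]\le Ct^{-\frac1{700}} .
$$
As $\dot R=\ep t^{\ep-1}$ and $\ep<\frac1{700}$, \eqref{diss} shows that $\frac d{dt}\mathcal L+\frac14K$ has an integrable upper bound. By \eqref{coer}, $\mathcal L$ is bounded below. Hence $\mathcal L$ is bounded and $K$ is integrable at infinity. Now \eqref{coer} and \eqref{shift} give $\|Zu\|_{H^{1/2}}^2+P\lesssim t^{-1}$, which with \eqref{higher} is \eqref{uniform}. Finally $\|Zu\|_2^2\lesssim K+R^2t^{-2}$, which gives \eqref{prop-est}. Bounded time intervals are covered by Lemma \ref{local}. \qed

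\section{Modified scattering}

We extend $F\in L^2(\B)$ by zero and define
$$
\cU_tF=t^{-\frac32}e^{-i\sqrt{t^2-|x|^2}}F(x/t),\qquad\widehat{\mathcal TF}(\xi)=(2\pi)^{\frac32}e^{\frac{3\pi i}4}\jb\xi^{-\frac52}F(v(\xi)).
$$
The map $\cU_t$ is an isometry. The map $\mathcal T:L^2(\B)\to L^2(\R^3)$ is unitary, because $\det\nabla v(\xi)=\jb\xi^{-5}$. Let
$$
w(t)=\cU_t^*u(t),\qquad\mu(t,y)=t^3\rho(t,ty),\qquad\cV(t,y)=tV(t,ty)=|y|^{-1}*\mu .
$$
Then $\mu=|w|^2$ on $\B$, $\partial_t\Phi=\cV/t$ and $\|\nabla\cV\|_2^2=8\pi tP$. If $F(t)$ is supported in a fixed compact subset of $\B$, then \eqref{eq} and Lemma \ref{wkb} give
\begin{equation}\label{pair}
\frac d{dt}(w,F)=\Big(w,\partial_tF+\frac it\cV F\Big)+(u,i\mathcal R_tF).
\end{equation}

\subsection{The weak limit}

\begin{prop}\label{weak}
For every $u_0\in H^{1/2}$ there is $w_\infty\in L^2(\B)$ such that, as $t\to\infty$,
$$
e^{i\Phi}w\rightharpoonup w_\infty\ \text{ in }L^2(\B),\qquad e^{i\Phi(t,v)}e^{it\La}u\rightharpoonup u_\infty:=\mathcal Tw_\infty\ \text{ in }H^{\frac12}.
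$$
The map $u_0\mapsto\|u_\infty\|_{H^{1/2}}$ is lower semicontinuous on $H^{1/2}$.
\end{prop}

\begin{proof}
Let $\cV^\flat=(t^{-2/3}+|y|^2)^{-1/2}*\mu$ and $\Phi^\flat=\int_1^t\cV^\flat\,dt'/t'$. Young's inequality and the conservation of mass give
$$
\|\cV-\cV^\flat\|_2\lesssim t^{-\frac16},\qquad\|\nabla\Phi^\flat\|_4\lesssim t^{\frac5{12}},\qquad\|\nabla^2\Phi^\flat\|_2\lesssim t^{\frac12}.
$$
For $\varphi\in C_0^\infty(\B)$ put $F=e^{-i\Phi^\flat}\varphi$, so that $\|F\|_{H^2}\lesssim t^{5/6}$. By \eqref{pair} and \eqref{R1},
$$
\Big|\frac d{dt}(w,F)\Big|\lesssim t^{-\frac76},
$$
with a constant depending only on $\varphi$ and on a bound for the mass. Hence $e^{i\Phi^\flat}w$ has a weak limit $w^\flat$. By \eqref{T}, $(e^{it\La}u,\mathcal TF)=(w,F)+O(t^{-1/6})$. So $e^{i\Phi^\flat(t,v)}e^{it\La}u\rightharpoonup\mathcal Tw^\flat$ in $L^2$, and also in $H^{1/2}$ by the energy bound. Since $\Phi-\Phi^\flat$ converges in $L^2$, the two asserted limits exist, and $|w_\infty|=|w^\flat|$.

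For fixed $t$, $(w(t),F(t))$ is continuous in $u_0$ by Theorem \ref{gwp}. The convergence as $t\to\infty$ is locally uniform in $u_0$, so $(w^\flat,\varphi)$ is continuous in $u_0$. Finally,
$$
\|u_\infty\|_{H^{\frac12}}=\|(1-|y|^2)^{-\frac14}w^\flat\|_2
$$
is the supremum of $|(w^\flat,\varphi)|$ over all $\varphi\in C_0^\infty(\B)$ with $\|(1-|y|^2)^{1/4}\varphi\|_2\le1$. It is therefore lower semicontinuous.
\end{proof}

\subsection{No loss of mass}

\begin{prop}\label{mass}
If $u_0$ is as in Theorem \ref{main}, then $\|w_\infty\|_2=\|u_0\|_2$.
\end{prop}

\begin{proof}
Let $k(t)=1+t\|Zu(t)\|_2$. By Proposition \ref{sharp}, $k(t)\lesssim t^{1/2}$ and $\|\nabla\cV\|_2\lesssim1$. By \eqref{prop-est}, there is a sequence of times $T\to\infty$ along which $k:=k(T)=o(T^{1/2})$. All limits $o(1)$ below refer to this sequence. We put
$$
H=k^{\frac12}T^{\frac14},\qquad r=(Hk)^{-\frac12},
$$
so that $k=o(H)$, $H=o(T^{1/2})$ and $rk=(rH)^{-1}=o(1)$.

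Fix $\theta<1$ and $\chi\in C_0^\infty(\B)$ with $0\le\chi\le1$ and $\chi=1$ for $|y|\le\theta$. By Lemma \ref{decomp},
$$
\chi w(T)=w_1+w_2,\qquad\|w_1\|_{H^1}+T\|w_2\|_2\lesssim k .
$$
Let $\varphi=w_1\min(1,H/|w_1|)$. Then $\varphi$ is supported in $\operatorname{supp}\chi$, $\|\varphi\|_\infty\le H$ and $\|\varphi\|_{H^1}\lesssim k$.

The truncation removes little mass. To see this, let $\eta_r\ge0$ be a standard mollifier at scale $r$, and let $f=\eta_r*(\chi w(T))$. Then $\|w_1-f\|_2\lesssim rk+k/T$. Also $|f|^2\le\eta_r*\mu(T)$ and $-\Delta\cV=4\pi\mu$, so $\|f\|_4^2\lesssim r^{-1}\|\nabla\cV\|_2\lesssim r^{-1}$. Hence
$$
\|w_1-\varphi\|_2=\|(|w_1|-H)_+\|_2\le\|w_1-f\|_2+H^{-1}\|f\|_4^2=o(1),
$$
and so $\|\chi w(T)-\varphi\|_2=o(1)$.

For $t\ge T$ let $F(t)=e^{-i(\Phi(t)-\Phi(T))}\varphi$. Then $\|F(t)\|_{H^1}\lesssim H(1+\log(t/T))$. The first term on the right of \eqref{pair} vanishes, so \eqref{R2} gives
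$$
\int_T^\infty\Big|\frac d{dt}(w,F)\Big|\,dt\lesssim H\int_T^\infty t^{-\frac32}\big(1+\log(t/T)\big)\,dt\lesssim HT^{-\frac12}=o(1).
$$
As $t\to\infty$, $(w,F)$ tends to $(w_\infty,e^{i\Phi(T)}\varphi)$. It follows that
$$
\int\chi\mu(T)\,dy=(w(T),\varphi)+o(1),\qquad|(w(T),\varphi)|\le\|w_\infty\|_2\|u_0\|_2+o(1).
$$
On the other hand, $1-\chi(v)\le(1-\theta^2)^{1/2}\La$. By Lemma \ref{decomp},
$$
\int\chi\mu(T)\,dy=(\chi(v)u(T),u(T))+o(1)\ge\|u_0\|_2^2-(1-\theta^2)^{\frac12}E+o(1).
$$
Letting $T\to\infty$ and then $\theta\to1$, we get $\|w_\infty\|_2\ge\|u_0\|_2$. The reverse inequality follows from the weak convergence.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The bound \eqref{uniform} is contained in Proposition \ref{sharp}. By Proposition \ref{mass}, both limits in Proposition \ref{weak} are strong in $L^2$. In particular $\mu(t)\to\mu_\infty:=|w_\infty|^2$ in $L^1(\R^3)$. Unimodular Fourier multipliers preserve all Sobolev norms, so interpolation with \eqref{higher} gives
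\begin{equation}\label{strong}
e^{i\Phi(t,v)}e^{it\La}u(t)\to u_\infty\quad\text{in }H^{\frac12}.
\end{equation}

It remains to identify the phase. Let $|\sigma|\le t^{1/2}$ and $\phi=e^{-i\sigma\cdot x/t}$. By \eqref{laws}, \eqref{comp0} and \eqref{uniform},
$$
|\partial_t\widehat\mu(t,\sigma)|=\Big|\int\nabla\phi\cdot(\mathbf j-y\rho)\,dx\Big|\lesssim\frac{|\sigma|}t\|Zu\|_2+\frac{|\sigma|^3}{t^3}\lesssim|\sigma|t^{-\frac32}.
$$
Hence $|\widehat\mu(t,\sigma)-\widehat\mu_\infty(\sigma)|\lesssim\min(1,|\sigma|t^{-1/2})$ for all $\sigma$. With $\cV_\infty=|y|^{-1}*\mu_\infty$, Plancherel's theorem gives
$$
\|\cV(t)-\cV_\infty\|_2^2\lesssim\int|\sigma|^{-4}\min(1,|\sigma|^2t^{-1})\,d\sigma\lesssim t^{-\frac12}.
$$
Therefore $\Phi(t)-\cV_\infty\log t$ converges in $L^2$ to a real function $\Psi$. Let $u_+=e^{-i\Psi(v)}u_\infty$. The change of variables $y=v(\sigma)$ shows that $\cV_\infty(v(\xi))$ is the function $B(\xi)$ of \eqref{phase}, which is thus finite almost everywhere. Now \eqref{asympt} follows from \eqref{strong} and dominated convergence.

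The mass and energy identities follow from \eqref{asympt} and $P\to0$. If $u_+$ satisfies \eqref{asympt}, then $|\widehat u_+|$ is the $L^2$ limit of $|\widehat u(t)|$. This determines $B$, and then $u_+$. For negative times we apply the result to $\bar u(-t)$. \qed

\subsection{Proof of Theorem \ref{generic}}

The weak convergence is Proposition \ref{weak}. Since $\|u(t)\|_{H^{1/2}}^2\le E$, the function $u_0\mapsto E-\|u_\infty\|_{H^{1/2}}^2$ is nonnegative. It is upper semicontinuous by Proposition \ref{weak}, so its zero set is a $G_\delta$. By Theorem \ref{main} this set contains $C_0^\infty$, and hence it is dense. On this set $\limsup\|u(t)\|_{H^{1/2}}\le\|u_\infty\|_{H^{1/2}}$, so the weak convergence is strong. \qed

\section{Appendix}

For a weight $m$, let $S^n(m)$ be the class of symbols with
$$
|\partial_x^\nu\partial_\xi^{\nu'}a|\lesssim m(x)\jb\xi^{n-|\nu'|}\quad\text{for all }\nu,\nu'.
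$$
The composition of operators with symbols in $S^n(m)$ and $S^{n'}(m')$ has its symbol in $S^{n+n'}(mm')$, and symbols in $S^0(1)$ give bounded operators on $L^2$ \cite[Sections 18.5--18.6]{ho}. The bounds depend only on the constants in the definitions. By mollification, every weight $m$ is comparable to one in $S^0(m)$. Thus, for any weight $m_1$,
\begin{equation}\label{calc}
\|m_1\,a(x,D)f\|_2\lesssim\|m_1m\,\La^nf\|_2\qquad\text{if }a\in S^n(m).
\end{equation}
For a Lipschitz function $\phi$ and a multiplier $q\in S^{1/2}(1)$, Schur's test gives
\begin{equation}\label{lip}
\|[q(D),\phi]\|_{L^2\to L^2}\lesssim\|\nabla\phi\|_\infty,\qquad\|[\phi,[\phi,\La]]\|_{L^2\to L^2}\lesssim\|\nabla\phi\|_\infty^2 .
\end{equation}
We say that a kernel $\kappa(\xi,\eta)$ has order $n$ if $|\partial^\nu\kappa|\lesssim\jb\eta^{n-|\nu|}\jb{\xi-\eta}^{C_\nu}$ for all $\nu$.

\begin{lm}\label{kernel}
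Let $m$ be a weight.

$(1)$ If $q\in S^n(1)$ is a multiplier and $|\partial^\nu\phi|\lesssim m$ for $|\nu|\ge1$, then
$$
\|[q(D),\phi]f\|_2\lesssim\|m\La^{n-1}f\|_2 .
$$

$(2)$ Let $\kappa$ be a symmetric kernel of order $n$ that vanishes on the diagonal. If $|\partial^\nu\phi|\lesssim m$ for $|\nu|\ge2$, then
$$
\Big|\int\phi\,d_\kappa\Big|\lesssim\int m|\La^{\frac n2-1}u|^2 .
$$
\end{lm}

\begin{proof}
Let $A$ be the operator with Fourier kernel $(2\pi)^{-3}\widehat\phi(\xi-\eta)\kappa(\xi,\eta)$. In case (1) we take $\kappa=q(\xi)-q(\eta)$ and $k=1$, so that $A=[q(D),\phi]$. In case (2) we have $\int\phi\,d_\kappa=(Au,u)$. By symmetry, $\nabla\kappa$ then also vanishes on the diagonal, and we take $k=2$. In both cases Taylor's formula gives
$$
\kappa(\eta+\sigma,\eta)=\sum_{|\nu|=k}\sigma^\nu c_\nu(\eta,\sigma),\qquad|\partial_\eta^{\nu'}\partial_\sigma^{\nu''}c_\nu|\lesssim\jb\eta^{n-k-|\nu'|}\jb\sigma^{C_{\nu'\nu''}} .
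$$
The symbol of $A$ is the oscillatory integral
$$
(2\pi)^{-3}\sum_{|\nu|=k}\int_{\R^6}e^{i(x-x')\cdot\sigma}c_\nu(\eta,\sigma)D^\nu\phi(x')\,dx'd\sigma .
$$
Integration by parts, first in $\sigma$ and then in $x'$, gains any powers of $\jb{x-x'}^{-1}$ and $\jb\sigma^{-1}$. So the symbol belongs to $S^{n-k}(m)$. Now (1) follows from \eqref{calc}. For (2) we apply \eqref{calc} to the first factor in
$$
|(Au,u)|\le\|m^{-\frac12}\La^{1-\frac n2}Au\|_2\,\|m^{\frac12}\La^{\frac n2-1}u\|_2 .\qedhere
$$
\end{proof}

The last two lemmas use the Calder\'on--Vaillancourt theorem: an operator whose amplitude is bounded, with all its derivatives, is bounded on $L^2$. In both lemmas $t\ge1$, and we write $\|f\|_{Z}=\|f\|_2+t\|Zf\|_2$.

\begin{lm}\label{decomp}
Let $\chi\in C_0^\infty(\B)$. Then $\|(\chi(y)-\chi(v))f\|_2\lesssim t^{-1}\|f\|_Z$. Moreover, $\chi(y)f=\cU_t(w_1+w_2)$, where $w_1,w_2$ are supported in $\operatorname{supp}\chi$ and
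$$
\|w_1\|_{H^1}+t\|w_2\|_2\lesssim\|f\|_Z .
$$
\end{lm}

\begin{proof}
Suppose that $q(y,\xi)=q_j(y,\xi)(v_j(\xi)-y_j)$, where the $q_j$ are bounded with all their derivatives. Then
$$
q(x/t,D)=q_j(x/t,D)Z_j-\frac it(\partial_{\xi_j}q_j)(x/t,D),
$$
so $\|q(x/t,D)f\|_2\lesssim t^{-1}\|f\|_Z$. The choice $q=\chi(y)-\chi(v(\xi))$ gives the first claim.

Let $\xi(y)=y(1-|y|^2)^{-1/2}$ be the inverse of $v$. Choose $\vartheta\in C_0^\infty(\R^3)$ equal to $1$ near $\xi(\operatorname{supp}\chi)$, and define
$$
\cU_tw_1=\chi(y)\vartheta(D)f,\qquad\cU_tw_2=\chi(y)(1-\vartheta(D))f .
$$
The symbol $\chi(y)(1-\vartheta(\xi))$ has the above form, because $|v(\xi)-y|\gtrsim1$ on its support. This bounds $w_2$. By Taylor's formula, $q=\chi(y)\vartheta(\xi)(\xi-\xi(y))$ has this form too. This bounds $w_1$, since
$$
\cU_tDw_1=t(D-\xi(y))\cU_tw_1=t\,q(x/t,D)f+(D\chi)(y)\vartheta(D)f .\qedhere
$$
\end{proof}

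\begin{lm}\label{wkb}
Let $F$ be independent of $t$ and supported in a compact set $\mathcal K\subset\B$. Define $\mathcal R_tF$ by $(\partial_t+i\La)\cU_tF=i\mathcal R_tF$. Then, with constants depending only on $\mathcal K$,
\begin{align}
\|\mathcal R_tF\|_2&\lesssim t^{-2}\|F\|_{H^2},\label{R1}\\
|(f,\mathcal R_tF)|&\lesssim t^{-2}\|f\|_Z\|F\|_{H^1},\label{R2}\\
\|e^{it\La}\cU_tF-\mathcal TF\|_2&\lesssim t^{-1}\|F\|_{H^2}.\label{T}
\end{align}
\end{lm}

\begin{proof}
Take $\chi\in C_0^\infty(\B)$ equal to $1$ near $\mathcal K$, and a real $S_0\in C_0^\infty(\R^3)$ equal to $-\sqrt{1-|y|^2}$ near $\operatorname{supp}\chi$. Put $S=tS_0(x/t)$ and $a=t^{-3/2}F(x/t)$, so that $\cU_tF=e^{iS}a$. We have
$$
S(x)-S(x')=(x-x')\cdot\bar\xi,\qquad\bar\xi=\int_0^1\nabla S_0(y'+\theta(y-y'))\,d\theta ,
$$
and $\bar\xi$ is symmetric in $(y,y')$. Hence $e^{-iS}\La e^{iS}$ has the amplitude
$$
\jb{\xi+\bar\xi}=\jb{\bar\xi}+v(\bar\xi)\cdot\xi+r(y,y',\xi).
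$$
On $\mathcal K$ we have $\jb{\nabla S_0}=-\partial_tS$ and $v(\nabla S_0)=y$. So the first two terms act on $a$ as $-\partial_tS+y\cdot D-\frac{3i}{2t}$. Since $\partial_ta+y\cdot\nabla a+\frac3{2t}a=0$, we conclude that $\mathcal R_tF=e^{iS}Qa$, where $Q$ has the amplitude $r$.

By Taylor's formula, $r=r_j\xi_j=r_{jk}\xi_j\xi_k$, where $r_j$ and $r_{jk}$ are bounded with all their derivatives in $(y,y',\xi)$. Integration by parts moves each factor of $\xi$ onto either function in the pairing $(a_1,Qa)$. A derivative that falls on the amplitude gives a factor $t^{-1}$. For $a_1=t^{-3/2}F_1(x/t)$ we thus obtain
$$
|(a_1,Qa)|\lesssim t^{-2}\min\big(\|F_1\|_2\|F\|_{H^2},\ \|F_1\|_{H^1}\|F\|_{H^1},\ t\|F_1\|_2\|F\|_{H^1}\big).
$$
The first bound is \eqref{R1}. The other two, with Lemma \ref{decomp}, bound $(\chi(y)f,\mathcal R_tF)$ as in \eqref{R2}. On the support of $1-\chi(y)$ we have $\mathcal R_tF=\La\cU_tF$, whose $L^2$ norm there is $O(e^{-ct}\|F\|_2)$ for some $c>0$. This proves \eqref{R2}.

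By \eqref{R1}, $e^{it\La}\cU_tF$ converges in $L^2$ at the rate stated in \eqref{T}. Its Fourier transform is
$$
t^{\frac32}\int e^{it(\jb\xi-y\cdot\xi-\sqrt{1-|y|^2})}F(y)\,dy .
$$
The only critical point of the phase is $y=v(\xi)$. There the phase vanishes, and its Hessian is positive definite with determinant $\jb\xi^5$. For smooth $F$, the method of stationary phase identifies the limit as $\mathcal TF$. The general case follows by density.
\end{proof}

\end{document}
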